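\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\IP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\ve}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\tin}{\text{ in }}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\Inf}{Inf}
\addtocounter{section}{-1}

\title{\large\textbf{NEAR-CRITICAL RANDOM INTERLACEMENTS:\\
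CORRELATION LENGTH AND DISCONNECTION}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the correlation length of the vacant set of random interlacements on
$\Z^d$, $d\ge3$, at distance $\ve$ from the critical level $u_*$, is at most
$\exp\{C\log^2(1/\ve)\}$, on both sides of the transition. The proof does not use the
known sharpness of the transition, and gives a new derivation of it. One of its tools is
a two-sided comparison, with polynomially small sprinkling, between random
interlacements and a Poisson cloud of walks of finite length. As an application, we
determine the principal exponential order, constant included, of the probability that a
regular body of size $N$ is disconnected from the boundary of a surrounding box, when the
level tends to $u_*$ and stays at least $\exp\{-c\sqrt{\log N}\}$ below it.
\end{abstract}

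\section{Introduction}

The vacant set $\cV^u$ of random interlacements on $\Z^d$, $d\ge3$, percolates when $u$
is below a critical level $u_*\in(0,\infty)$, and does not when $u$ is above it, see
\cite{S10,SS}. This level is expected to govern the way in which interlacements cut a large
body off from its surroundings: the cheapest strategy should be to raise the local level to
$u_*$ around the body. Li and Sznitman \cite{LS} obtained a lower bound along these lines.
Upper bounds are due to Sznitman \cite{S17} for a box, and to Nitzschner and Sznitman
\cite{NS} for general bodies, by means of their solidification estimates. These bounds
involve two auxiliary levels $\overline u\le u_*\le u_{**}$, and the main question left open
in \cite{NS} was whether the three coincide. Duminil-Copin, Goswami, Rodriguez, Severo
and Teixeira proved in \cite{D1,D2,D3} that they do; see also \cite{GRS}.

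All these results concern a level at a fixed distance $\ve$ from $u_*$. They take effect
beyond a correlation length, and to our knowledge no upper bound on this length in
terms of $\ve$ has been published. In the present article we bound it by a quasi-polynomial
function of $1/\ve$, and we use the bound to follow the cost of disconnection into the
near-critical regime.

Let us state the results. We write $B_R$ for the sup-norm ball of radius $R$ in $\Z^d$
centered at the origin, $\partial B_R$ for the corresponding sphere, and set
\begin{equation}\label{0.1}
\xi(\ve)=\exp\{c_0\log^2(1/\ve)\},
\end{equation}
where $c_0$ depends only on $d$. Our main result, Theorem \ref{main}, asserts that for
small $\ve$ and all $R\ge\xi(\ve)$,
\begin{align}
&\IP[B_R\lr\partial B_{2R}\tin\cV^{u_*+\ve}]\le e^{-R^c},\label{0.2}\\
&\IP\big[B_R\nlr\infty\tin\cV^{u_*-\ve}\cap
(\Z^2\times[-\xi(\ve),\xi(\ve)]^{d-2})\big]\le e^{-R^c},\label{0.3}
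\end{align}
with $c>0$ independent of $\ve$. Seen from scale $R$, the critical window thus has width
at most $\exp\{-c\sqrt{\log R}\}$.

For the application, let $A\subset(-b,b)^d$ be compact, with the same Brownian capacity
$\Cp(A)$ as its interior. As in \cite{NS}, we consider the event
\begin{equation}\label{0.4}
\cD_N^u=\{(NA)\cap\Z^d\nlr\partial B_{[bN]}\tin\cV^u\}.
\end{equation}
We show in Theorem \ref{disc} that when $\ve_N\to0$ and
$\ve_N\ge\exp\{-c\sqrt{\log N}\}$,
\begin{equation}\label{0.5}
\lim_N\ \frac1{\ve_N^2N^{d-2}}\log\IP[\cD_N^{u_*-\ve_N}]=-\frac{\Cp(A)}{4d\,u_*}.
\end{equation}

The correlation length is believed to be a power of $1/\ve$, with exponent $2$ when
$d=3$, cf.~\cite{W}. We do not reach a power, and we do not decide whether $\cV^{u_*}$
percolates. For Bernoulli percolation, the bound $\exp\{C\ve^{-2}\}$ was obtained in
\cite{DKT}. The recent proofs of the absence of critical percolation and of polynomial
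one-arm decay for that model, see \cite{KN,WY,F} and the references therein, rest on
correlation inequalities that are not available here.

We now outline the proof of \eqref{0.2} and \eqref{0.3}. We first replace the
interlacement by a Poisson cloud of walks of length $r$, with $r$ a power of $1/\ve$. A
comparison with such clouds is also central to \cite{D3}. Ours comes from a different
construction: we cover a long walk by pieces that branch off each other near their ends,
and apply the soft local times of \cite{PT} to the Markov chain formed by the pieces. In
the finite range model, we then show that declaring open a fraction $r^{-C}$ of all boxes of a
given size, \emph{even a size much larger than any power of $r$}, is worth less than a small
decrease of the level, unless the model is already visibly supercritical. We open boxes
in this way on about $\log r$ scales, with consecutive ratios $r^C$. This makes two-arm
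events unlikely between any two consecutive scales. As a consequence, the Fourier spectrum
of a crossing event must either branch at each scale, and then has high degree, or involve
the opened boxes. Both possibilities give a sharp threshold. The two factors $\log r$, one
from the number of scales and one from their ratio, account for the square in \eqref{0.1}.
The classical arguments that enter along the way are credited where they appear.

Section 1 contains the finite range approximation. Section 2 evaluates the price of
opening boxes. Section 3 contains the two-arm estimate and the spectral argument. We
prove \eqref{0.2} and \eqref{0.3} in Section 4, and \eqref{0.5} in Section 5. The Appendix
provides an estimate on entrance distributions.

Throughout, $c$ and $C$ stand for positive constants that depend only on $d$ and may
vary from line to line. Numbered constants keep their value.

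\section{Finite range approximation}

The object of this section is Theorem \ref{sand}, which compares $\cV^u$ with the vacant
set of a cloud of finite walks.

We begin with notation. We write $|x|$ for the sup-norm, $B(x,n)$ and $\partial B(x,n)$
for balls and spheres, and round non-integer radii down. Paths are nearest-neighbor paths,
whereas $*$-paths may also make diagonal steps. We denote by $P_x$ the law of the
discrete time simple random walk $X$, by $g$ its Green function, and by $H_F$,
$\widetilde H_F$ the entrance and return times of $F$. For finite $F$, the equilibrium measure
is $e_F(x)=P_x[\widetilde H_F=\infty]1_F(x)$, and $\cp(F)$ is its mass. The interlacement
at level $u$ consists of the trajectories with label at most $u$ in a Poisson process with
intensity $\nu\otimes du$, see \cite{S10}. Its vacant set satisfies
$\IP[F\subseteq\cV^u]=e^{-u\cp(F)}$. Events are called increasing when they are so as
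functions of the set of vacant, or \emph{open}, sites.

We will twice use \emph{soft local times} \cite[Section 4]{PT}. Let $Z_1,Z_2,\dots$ be random
elements of a countable measure space, such that $Z_i$ has conditional density $q_i$ given the
past. Take a Poisson process on the product of this space with $(0,\infty)$, and call the
second coordinate the height. Put $G_0=0$ and $G_i=G_{i-1}+\xi_iq_i$, where $\xi_i$ is the
least number for which a new point lies on or under the graph of $G_i$, and let $Z_i$ be
the first coordinate of this point. Then $(Z_i)$ has the prescribed law, and the $\xi_i$ are
i.i.d.~standard exponential variables independent of it.

Let $\nu_T$ be the measure $\sum_xP_x$ on paths $(\gamma_0,\dots,\gamma_{T-1})$. Given a
large integer $r$, we call \emph{obstacles} the points of a Poisson process with intensity
$\frac ur\nu_r$. We write $\cW^u$ for the set of sites that they do not visit, $\bP_u$ for its law, and
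\begin{equation}\label{delta}
\delta=r^{-1/40}.
\end{equation}

\begin{thm}\label{sand}
For $r\ge C$, $u\in[\frac14u_*,4u_*]$, $R\ge1$, and any increasing event $E$ that depends
only on $B_R$,
\[
\IP[\cV^{u+\delta}\in E]-R^de^{-r^c}\le\bP_u[E]\le\IP[\cV^{u-\delta}\in E]+R^de^{-r^c}.
\]
\end{thm}

\begin{proof}
Let $S=[r^{19/20}]$, $T\in\{r,r+2S\}$ and $a\in[\frac{u_*}{8r},\frac{8u_*}r]$. A \emph{chain}
from $x$ is a sequence $\gamma^1,\dots,\gamma^n$ of paths with $T$ sites, built as follows.
The first is a random walk from $x$. Given $\gamma^k$, choose $i_k$ uniformly in
$[T-S,T)$ and $j_{k+1}$ uniformly in $[0,S)$. Give $\gamma^{k+1}$ fresh independent
steps, and translate it so that $\gamma^{k+1}_{j_{k+1}}=\gamma^k_{i_k}$. The paths form a
Markov chain, whose transition density with respect to $\nu_T$ is
\[
q(\gamma',\gamma)=S^{-2}\sum_{i\ge T-S}\ \sum_{j<S}1\{\gamma'_i=\gamma_j\},
\]
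and $\nu_T$ is invariant. The \emph{spine} is the concatenation of the segments
$\gamma^k[j_k,i_k]$, with $j_1=0$. It is a simple random walk of independent duration
asymptotic to $n(T-S)$.

Start a Poisson number of chains, with mean $a/n$, from each site of a box so large that
other chains could not come within distance $T$ of $B_R$. Since
$\sum_xP_x[H_F\le t]\sim t\cp(F)$ for finite $F$, the set of sites in $B_R$ missed by the spines
converges in law to $\cV^{a(T-S)}\cap B_R$ as $n\to\infty$. Generate all paths of all chains
by soft local times with respect to $\nu_T$, and let $G$ be the final soft local time. With
$\delta'=\delta/(8u_*)$, we claim that
\begin{equation}\label{1.2}
\limsup_n\sum_{\gamma\cap B_R\ne\emptyset}\nu_T(\gamma)\,
E\big[(|G(\gamma)-a|-a\delta')_+\big]\le R^de^{-r^c}.
\end{equation}

Fix such a $\gamma$. One has $E[G(\gamma)]=a$. The first paths of the chains contribute $a/n$
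to this mean, and can be ignored. Set $f(y)=\#\{j<S;\gamma_j=y\}$ and
\[
\sigma=\max_x\sum_yg(x,y)f(y)\le CS^{2/d}\max f.
\]
The number of visits of the walk to a site has a geometric tail. The paths with
$\max f>S^{1/10}$ therefore contribute at most $R^de^{-r^c}$ to \eqref{1.2}, and we may
assume that $\sigma\le S^{4/5}$.

A chain contributes $S^{-2}Y_1$ to $G(\gamma)$, where $Y_k=\sum_{k\le j<n}\xi_jA_j$ and
$A_j=\sum_{t\ge T-S}f(\gamma^j_t)$. Condition on the first $k-1$ paths, on the
corresponding $\xi_j$, and on all indices $i_\cdot,j_\cdot$. The points $\gamma^j_t$, with
$j\ge k$ and $t\ge T-S$, are then distributed as the positions, at distinct times, of a walk from
a fixed site. Denoting the conditional expectation by $E_k$, we find that
$E_k[\sum_{j\ge k}A_j]\le\sigma$. Kac's moment formula gives
$E_k[A_j^p]\le p!\,\sigma^{p-1}E_k[A_j]$. Since
$Y_k^p=\sum_{j\ge k}\sum_{i=1}^p\binom pi(\xi_jA_j)^iY_{j+1}^{p-i}$, induction on $p$ yields
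\[
E_k[Y_k^p]\le(p!)^2\,2^p\sigma^{p-1}E_k\Big[\sum_{j\ge k}A_j\Big].
\]
So $G(\gamma)$ is a compound Poisson variable whose L\'evy measure $\mu$ satisfies
$\int y^p\,d\mu\le2a(p!)^2(2S^{-6/5})^{p-1}$. With $p=[r^{1/100}]$, we see that the jumps larger than
$y_0=r^{-11/10}$ have total mean at most $e^{-r^c}$. By Bernstein's inequality, the sum of the other
jumps deviates from its mean by more than $t$ with probability at most
$2\exp\{-t^2/(2y_0(a+t))\}$. As $\delta^2a/y_0\ge cr^{1/20}$, the claim \eqref{1.2} follows.

If a point $(\gamma,h)$ is added to the Poisson process, the construction is unchanged until
the graph reaches it. It is thus used exactly when $h\le G(\gamma)$, with $G$ computed without
it. By the Mecke formula, the sum in \eqref{1.2} is the expected number of points, with path meeting
$B_R$, that are used with height above $a(1+\delta')$ or unused with height below $a(1-\delta')$.

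Take $T=r$ and $a=(u-\delta)/(r-S)$, so that $a(1+\delta')\le u/r$. In the absence of exceptional
points, the spines are covered in $B_R$ by the paths of height at most $u/r$. This gives the
second inequality. Take next $T=r+2S$ and $a=(u+\delta)/(r+S)$, so that $a(1-\delta')\ge u/r$.
The middle part $\gamma[S,S+r)$ of a used path lies in a spine, and the middle parts of the paths
of height at most $u/r$ form a Poisson process with intensity $\frac ur\nu_r$. This gives the first
inequality.
\end{proof}

\section{Opening boxes}

In this section and the next we work with the finite range model. We add randomly placed open
boxes to it, and ask which densities of boxes can be paid for by lowering the level by $1/r$. The
answer is given by Propositions \ref{remove} and \ref{alt}.

Let $\theta_n(u)=\bP_u[0\lr\partial B_n]$ for $n\ge1$, $\theta_0=1$, and
$L_*=[\exp\{c_1\log^2r\}]$. The constant $c_1$ will be fixed in Section 3, the constants of the
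present section do not depend on it, and $r$ is assumed large. Until the end of the proof of
Proposition \ref{merge} we suppose that
\begin{equation}\label{hyp}
u_0\in[\tfrac12u_*,2u_*]\quad\text{and}\quad\theta_{L_*^4}(u_0)\ge L_*^{-8d}.
\end{equation}
We put $u_1=u_0-2/r$ and $u_2=u_0-4/r$, and let $u$ range over $[\frac13u_*,u_1]$.

A \emph{$w$-cloud of density $\rho$} is obtained by declaring each site $x$ a center,
independently with probability $1-\exp\{-\rho w^{-d}\}$, and opening $B(x,w)$ for every
center, regardless of the obstacles. A \emph{fine cloud of intensity $s$} opens $B(x,2r)$ with
probability $1-e^{-s}$. The centers may be restricted to a given set. Different clouds are
independent of each other and of the obstacles.

All our models are thus functions of independent Bernoulli variables, one for each possible obstacle
or center, with parameters of the form $1-e^{-\lambda_i}$. In particular, the FKG inequality holds.
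We write $E_i$, or $E_\cJ$, for the integration over one variable, or over a set $\cJ$ of variables, and
put $\Inf_i(F)=\frac12E|F-E_iF|$. If $F$ is monotone and depends on finitely many variables, Russo's
formula and a telescoping sum give
\begin{equation}\label{inf}
\Inf_i(F)\le\lambda_i\,|\partial_{\lambda_i}E[F]|\quad\text{and}\quad
\tfrac12E|F-E_\cJ F|\le\sum_{i\in\cJ}\Inf_i(F).
\end{equation}
For an indicator function one has $\frac12E|F-E_\cJ F|=E[(F-E_\cJ F)^2]$.

Our first lemma is a finite volume form of the argument of \cite{DRT}.

\begin{lem}\label{mf}
For $n\le L_*$, one has $\theta_n(u)\ge r^{-3}$.
\end{lem}

\begin{proof}
Determine whether $0\lr\partial B_n$ by exploring the clusters of $\partial B_k$ in $B_n$, with $k$
uniform in $\{1,\dots,n\}$. Each variable is revealed with probability at most $Cr\Sigma_n/n$, where
$\Sigma_n=\sum_{k<n}\theta_k$. By the inequality of \cite{OSSS}, the variance of an indicator function
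is at most twice the sum of the influences weighted by these probabilities. Since
$1-\theta_n\ge c$, we obtain
\[
|\theta_n'|\ge\frac{c\,n}{r\,\Sigma_n}\,\theta_n.
\]
Take $n=L_*^4$. If $\Sigma_n(u_0-1/r)\le L_*^2$, integration gives
$\theta_n(u_0)\le\exp\{-cL_*^2/r^2\}$, against \eqref{hyp}. On $[u_1,u_0-1/r]$ we therefore have
\[
\sum_{L_*\le k<n}\frac{|\theta'_k|}k\ge\frac cr\sum_{L_*\le k<n}\frac{\theta_k}{\Sigma_k}
\ge\frac cr\log\frac{\Sigma_n}{\Sigma_{L_*}}\ge\frac cr\log L_*.
\]
The integral of the left side over this interval is at most $4\,\theta_{L_*}(u_1)\log L_*$, and the claim follows.
\end{proof}

We next recall a reflection argument, cf.~\cite{C}. Consider an FKG model that is invariant under the
symmetries of $\Z^d$. Suppose that for each $1\le t\le w$ some $z$ with $z_1=t$ is connected to $0$ in
$B_{w'}$ with probability at least $p$. By reflection in the plane $\{x_1=t\}$, the sites $0$ and $2te_1$
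are connected in $B_{w'}\cup B(2te_1,w')$ with probability at least $p^2$. Two given neighbors are both open with at
least the same probability. Moving one coordinate at a time, we get
\begin{equation}\label{refl}
P[y\lr y'\tin B_{w+w'}]\ge p^{4d},\quad\text{for }y,y'\in B_w.
\end{equation}
In particular, by Lemma \ref{mf},
\begin{equation}\label{poly}
\bP_u[y\lr y'\tin B_{2w}]\ge w^{-C},\quad\text{for }y,y'\in B_w\text{ and }r\le w\le L_*.
\end{equation}

In the next two statements, $E=\{U\lr U'\tin\Lambda\}$, where $\Lambda$ is finite and
$U,U'\subseteq\Lambda$. The first is a comparison of derivatives in the style of \cite{AG}. The model
has no useful finite energy property, and the FKG inequality takes the place of local surgery.

\begin{lem}\label{fine}
There is a constant $c_2$ such that the probability of $E$ at level $u$, in the presence of a fine
cloud of intensity $s\le r^{-c_2}$ whose centers satisfy $B(x,10r)\subseteq\Lambda$, is at most
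$\bP_{u-1/r}[E]$.
\end{lem}

\begin{proof}
Call this probability $p(u,s)$. Then $\partial_sp=\sum_xP[E^x\setminus E]$, where $E^x$ is the event
that $E$ occurs once $B(x,2r)$ is opened. Let $\cJ_x$ be the set of variables whose obstacle or box
meets $B(x,10r)$. Condition on all other variables, and let $e$ be the conditional probability of $E$.

On $E^x$ there are $y,y'\in B(x,2r+1)$ such that $y$ belongs to $U$ or is connected to it in $\Lambda$,
and likewise for $y'$ and $U'$. For fixed $y,y'$ this is an increasing event. Together with
$\{y\lr y'\tin B(x,10r)\}$, which is independent of the conditioning, it implies $E$. By FKG and
\eqref{poly}, the conditional probability of $E^x\setminus E$ is at most
$\min\{1-e,r^Ce\}\le2r^Ce(1-e)$. Averaging, summing over $x$ and using \eqref{inf}, we find that
\[
\partial_sp\le r^C(|\partial_up|+s\,\partial_sp).
\]
If $c_2$ is large, the last term can be absorbed in the left side, and $p$ is non-decreasing along the
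segment from $(u,s)$ to $(u-1/r,0)$.
\end{proof}

The following observation, which goes back to \cite{GM}, will serve three times. Let $X$ be the union
of $U$ and of the sites connected to $U$ in $\Lambda$. Given the clouds, the event $\{X=X_0\}$ depends only
on the obstacles that come within distance $1$ of $X_0$. By resampling the corresponding variables,
\begin{equation}\label{fresh}
\begin{array}{l}
\text{we obtain a set $\cW'$ with law $\bP_u$, independent of $X$ and of the clouds,}\\
\text{which agrees with $\cW^u$ at all sites at distance more than $2r$ from $X$.}
\end{array}
\end{equation}
The same holds for a pair of such sets.

Put $s_0=r^{-c_2-1}$. We say that a density $\rho$ is \emph{admissible at scale} $w\ge r$ when, at level
$u_1$ and with a fine cloud of intensity $s_0$,
\begin{equation}\label{adm}
P[y\lr y'\tin B_{50w}]\ge4\rho/s_0^2,\quad\text{for all }y,y'\in B_{3w}.
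\end{equation}
By \eqref{poly}, there is an integer $c_3\ge10$ such that
\begin{equation}\label{adm0}
w^{-c_3}\text{ is admissible at scale $w$, for }r\le w\le L_*/3.
\end{equation}

\begin{prop}\label{remove}
Add at most $\sqrt r$ clouds to the model at level $u$. Assume that each of them has a density that is admissible at
its scale $w$, and centers that satisfy $B(x,100w)\subseteq\Lambda$. Then the probability of $E$ is at most
$\bP_{u-1/r}[E]$.
\end{prop}

For $E=\{B_m\lr\partial B_n\}$ the condition on the centers is immaterial, here and in Lemma \ref{fine}, as one
can discard the boxes that miss $B_n$ and take $\Lambda$ large.

\begin{proof}
Grouping the centers into cubes of side $w$, we dominate a $w$-cloud of density $\rho$ by opening the boxes
$B(z,2w)$, for the relevant $z\in w\Z^d$, independently with probability $\rho$. We replace these random boxes one
at a time, each by two fine clouds of intensity $s_0$ with centers in $B(z,52w)$. At the end, the total
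intensity is at most $C\sqrt r\,s_0\le r^{-c_2}$, and Lemma \ref{fine} applies. So it suffices to check that one
replacement does not decrease the probability of $E$.

Consider the configuration containing neither the box nor its two clouds. Let $X$ and $X'$ be the sets
attached to $U$ and $U'$ as above. Suppose that $E$ fails, but holds when $B(z,2w)$ is opened. There are then
sites $y\in X$ and $y'\in X'$ in $B(z,3w)$. By \eqref{fresh} and \eqref{adm}, with conditional probability
at least $4\rho/s_0^2$ they are joined in $B(z,50w)$ by a path in the union of $\cW'$ and of the first cloud.
Let $x$ be the last point of this path within distance $2r$ of $X$, and $x'$ the first point from $x$ onwards
within distance $2r$ of $X'$. Once the first cloud is added, the points in between are open in the true
configuration. So $E$ occurs if $x$ and $x'$ are centers of the second cloud, which has probability at least
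$s_0^2/4$. The two clouds thus bring about $E$ with conditional probability at least $\rho$, as required.
\end{proof}

The density in \eqref{adm0} deteriorates with the scale. The next proposition removes this defect, except
in a situation where long connections are already very likely.

\begin{prop}\label{alt}
There is an integer $c_4\ge10$ such that for each $r\le w\le L_*/6$, at least one of the following holds:
\begin{itemize}
\item[{\rm a)}] $r^{-c_4}$ is admissible at scale $w$,
\item[{\rm b)}] $\bP_{u_2}[B_{3w}\nlr\partial B_{3kw}]\le ke^{-r}$ for all $k\ge2$.
\end{itemize}
\end{prop}

\begin{proof}
We work at level $u_1$. Put $n=3w$, $m=[r^8/s_0]$, and
\[
Z=\{z_1;\ \bP_{u_1}[0\lr z\tin B_{4n}]\ge1/m\}\subseteq[-4n,4n].
\]
This set is symmetric and contains $0$.

\smallskip
\emph{First case: $|Z|>n/m$.} By reflection and FKG, each point of $Y=\{0\}\times(2Z)^{d-1}$ is connected to
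$0$ in $B_{12n}$ with probability at least $m^{-2d}$. Fix $1\le t\le n$, and let $X$ be the cluster of $0$
in $\cW^{u_1}\cap B_t$. With probability at least $r^{-3}/2d$ it contains a site $x$ with $x_1=t$. For
$y\in Y$, the set $\cW'$ of \eqref{fresh} then contains a path from $x+y$ to $x$ in $B_{13n}$ with
probability at least $m^{-2d}$. If the first point of this path within distance $2r$ of $X$ is a center of
a fine cloud of intensity $s_0$, then $0\lr x+y$. In the presence of this cloud we thus have
\[
\sum_{z:\,z_1=t}P[0\lr z\tin B_{15n}]\ge c\,r^{-3}s_0\,m^{-2d}(n/m)^{d-1}.
\]
Some term of the sum is at least $r^{-C}$, and a) follows from \eqref{refl}.

\smallskip
\emph{Second case: $|Z|\le n/m$.} Let $E_1$ be the sure event, and $E_k=\{B_n\lr\partial B_{kn}\}$ for
$k\ge2$. At step $k\ge1$ we add a fine cloud with centers in $\{(k-3)n\le|y|\le(k+3)n\}$, and let its
intensity $s$ increase from $0$ to $s_0$. Write $p(s)$ for the probability of $E_{k+1}$, and $p_k$ for that
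of $E_k$ before the step.

Let $X$ be attached to $U=B_n$. On $E_k\setminus E_{k+1}$, it contains a path from some
$x_0\in\partial B_{kn}$ to $\partial B(x_0,n)$, within $B(x_0,n)$. One coordinate takes more than $n$
values on this path. We can therefore choose points $x_1,\dots,x_m$ on it whose differences in that
coordinate avoid $Z$. Call $x_i$ successful if it is connected to $\partial B_{(k+1)n}$ in
$\cW'\cap B(x_0,3n)$. By Lemma \ref{mf} and symmetry, this has probability at least $r^{-3}/2d$. Two
distinct points $x_i$ are connected in that set with probability less than $1/m$. By the Cauchy--Schwarz
inequality, the expected number of clusters of that set containing a successful point is at least
\[
\frac{(mr^{-3}/2d)^2}{2m}\ge\frac r{s_0}.
\]
In each such cluster, follow a path from $\partial B_{(k+1)n}$ until it first comes within distance $2r$
of $X$. The end points are distinct, and a center at any one of them brings about $E_{k+1}$. Russo's
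formula now gives $p'(s)\ge\frac r{s_0}(p_k-p(s))$, so that $p_{k+1}\ge p_k-e^{-r}$. The total intensity
added at a site is at most $7s_0$, and b) follows from Lemma \ref{fine}.
\end{proof}

\section{Two-arm events and the spectrum}

This section is the core of the article. We show that on some scale below $L_*$, a box is connected to a
larger one with a probability that is polynomially close to $1$ in the ratio of their sizes.

\begin{prop}\label{hole}
If $c_1$ is large enough, there are integers $w\ge r$ and $\ell\ge r^{30}$, with $\ell w\le L_*$, such that
$\ell^{-1/3}$ is admissible at scale $3w$ and
\begin{equation}\label{3.1}
\bP_{u_2}[B_w\nlr\partial B_{\ell w}]\le\ell^{-d-1}.
\end{equation}
\end{prop}

The proof occupies the whole section. We define
\begin{gather*}
\ell=r^{3c_4},\qquad\beta=\ell^{-d-1},\qquad M=\beta^{-200},\qquad K=\lceil2\log_2r\rceil,\\
w_k=4r(100M)^k,\qquad W=M^3w_K.
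\end{gather*}
Then $W\le\exp\{C\log^2r\}$, and we fix $c_1$ so that $(9W)^{3c_3+2}\le L_*$. If b) of Proposition \ref{alt}
holds for some $w'\in[r,W]$, then by \eqref{adm0} the pair $(3w',(9w')^{3c_3})$ has the required properties.
We may therefore assume that $r^{-c_4}=\ell^{-1/3}$ is admissible at every scale in $[r,W]$. Arguing by
contradiction, we also assume that
\begin{equation}\label{3.2}
\bP_{u_2}[B_w\nlr\partial B_{\ell w}]\ge\beta,\quad\text{for all }r\le w\le W/3.
\end{equation}

For $t\in[0,1]$, let $\bQ_t$ govern the model at level $u_1-t/r$ to which we add, for each $0\le k<K$, two
$w_k$-clouds: a \emph{fixed} one of density $M^{-1/2}$, and a \emph{growing} one of density $M^{-(2-t)/8}$.
Together they form one cloud of density $\rho(t)$, with
\begin{equation}\label{3.3}
\rho(t)\le2M^{-1/8}\le r^{-c_4}\quad\text{and}\quad\rho'(t)/\rho(t)\ge\tfrac1{16}\log M.
\end{equation}
By Proposition \ref{remove} and \eqref{3.2},
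\begin{equation}\label{3.4}
\bQ_t[B_w\nlr\partial B_{\ell w}]\ge\beta,\quad\text{for }r\le w\le W/3\text{ and }t\in[0,1].
\end{equation}

Let $\mathcal A_k(x)$ be the event that the annulus $B(x,Mw_k)\setminus B(x,w_k)$ contains two distinct
open clusters, each of which joins a neighbor of $B(x,w_k)$ to $\partial B(x,Mw_k)$. Its probability
$\alpha_k(t)$ under $\bQ_t$ does not depend on $x$. As in \cite{AKN}, we bound it by counting mergers of
clusters. The two arms may be connected through the inner box, and this is where \eqref{3.4} is needed.

\begin{lem}\label{arms}
For $0\le k<K$, one has $\int_0^1\alpha_k(t)\,dt\le M^{-1/10}$.
\end{lem}

\begin{proof}
Write $w=w_k$. The clouds of larger scale meet $B(x,Mw)$ with probability at most $CKM^{-1/8}$. At this
cost we remove them, and \eqref{3.4} remains true.

Let $\Lambda=B_{Mw/4}$ and $x\in B_{Mw/8}$. Call \emph{marks} the centers of the fixed $w$-cloud that lie in
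$\Lambda$. Let $Z$ be the number of classes of marks, two marks being equivalent when they are equal or
connected in $\Lambda$. Let $Z_x^+\le Z\le Z_x^-$ be the values obtained by opening, respectively closing, all
sites of $B(x,w)$. Finally, let $O_x$ be the event that $B(x,2\ell w)$ contains no mark.

Suppose that $\mathcal A_k(x)\cap O_x$ occurs. The initial portions of the two arms lie in distinct clusters of
$\Lambda\setminus B(x,w)$. If both clusters contain a mark, then $Z_x^--Z_x^+\ge1$. Otherwise, the
configuration without the fixed $w$-cloud has a cluster in $B(x,Mw/16)\setminus B(x,w)$ that crosses this annulus
and meets no box of that cloud. There are at most $Cw^d$ crossing clusters, they are independent of the cloud, and the
$w$-neighborhood of each has at least $cMw^d$ sites. Since $w\le\exp\{C\log^2r\}$, it follows that
\begin{equation}\label{3.5}
\begin{split}
\alpha_k(t)&\le CKM^{-1/8}+C\ell^dM^{-1/2}+Cw^de^{-c\sqrt M}+E[Z_x^--Z_x^+;O_x]\\
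&\le CKM^{-1/8}+E[Z-Z_x^+]+E[Z_x^--Z;O_x].
\end{split}
\end{equation}

We now condition on the fixed $w$-cloud, and write $z(t)$ for the conditional mean of $Z$. It is
non-increasing, and $\int_0^1|z'|\,dt$ is at most the number of marks, whose expectation is at most
$CM^{d-1/2}$. In Russo's formula, the terms coming from the growing $w$-cloud give
\begin{equation}\label{3.6}
\sum_xE[Z-Z_x^+]\le M^{1/4}w^d\,|z'(t)|.
\end{equation}

For the last term of \eqref{3.5}, suppose that $O_x$ occurs, and let
$H=\{B(x,w)\nlr\partial B(x,\ell w)\}$. By \eqref{3.4}, the conditional probability of $H$ is at least
$\beta$. On $H$, no open path between marks visits $B(x,w)$, so that $Z=Z_x^-$. Both $Z_x^-$ and $1_H$ are
decreasing, and the FKG inequality gives $E[Z1_H]\ge P[H]E[Z_x^-]$. If $\cJ_x$ denotes the set of
remaining variables whose obstacle or box meets $B(x,\ell w)$, we obtain
\[
\beta\,E[Z_x^--Z]\le{\rm Cov}(Z,1_H)\le E|Z-E_{\cJ_x}Z|\le2\sum_{i\in\cJ_x}\Inf_i(Z).
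\]
Here the two clouds of each smaller scale are treated as one. Each variable belongs to at most
$C(\ell w)^d$ of the sets $\cJ_x$, and satisfies $|\lambda_i'(t)|\ge c\lambda_i(t)/r$. By \eqref{inf},
\begin{equation}\label{3.7}
\sum_x1_{O_x}E[Z_x^--Z]\le C\beta^{-1}r(\ell w)^d\,|z'(t)|.
\end{equation}
We integrate \eqref{3.6} and \eqref{3.7} over $t$ and over the fixed cloud, and divide by $|B_{Mw/8}|$. The
last two terms of \eqref{3.5} then contribute at most $CM^{-1/4}+C\beta^{-1}r\ell^dM^{-1/2}$, and the lemma
follows.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{hole}]
Let $\Delta=w_K$ and $m=2M\Delta$, and consider the increasing sequence of events
\[
E_j=\{B_{m+2j\Delta}\lr\partial B_{(2\ell+1)m-2j\Delta}\},\quad0\le j\le M.
\]
Fix $j<M$ such that $b(t)=\bQ_t[E_{j+1}\setminus E_j]$ has integral at most $1/M$ over $[0,1]$. Put
$F=1_{E_j}$ and $p(t)=\bQ_t[E_j]$. By Lemma \ref{mf}, and by \eqref{3.4} with $w=2m$,
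\begin{equation}\label{3.8}
\beta\le p(t)\le1-\beta.
\end{equation}
From now on the two clouds of each scale are treated as one. By \eqref{inf} and \eqref{3.3}, the influences on $F$
of the cloud variables add up to at most $16p'/\log M$, and those of the obstacle variables to a number
$I\le Crp'$.

Let $F=\sum_\cS F_\cS$ be the orthogonal Fourier--Walsh decomposition of $F$ under $\bQ_t$, indexed by sets of
variables, and call $E[F_\cS^2]$ the \emph{mass} of $\cS$. The non-empty sets have total mass $p(1-p)$, and
those containing $i$ have total mass $\Inf_i(F)$. The \emph{location} of an obstacle variable is the starting
point of its path. We distribute the non-empty sets among four classes, each set going to the first class that fits it.

\smallskip
1) Sets containing a cloud variable. Their mass is at most $16p'/\log M$.

\smallskip
2) Sets with a location $x$ such that $|x|\le m+(2j+1)\Delta$ or $|x|\ge(2\ell+1)m-(2j+1)\Delta$. The event
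$E_{j+1}$ does not depend on such obstacles. So the mass of this class is at most
$E[(F-1_{E_{j+1}})^2]=b(t)$.

\smallskip
3) Sets that, for some $k<K$ and $z\in\frac14w_k\Z^d$, have a location in $B(z,w_k/2)$ but none in
$B(z,2Mw_k)\setminus B(z,w_k/2)$. We bound their mass by an annulus estimate of the type used in \cite{GPS}.
Fix $k$ and $z$. Let $\mathcal I$ consist of the obstacle variables located in $B(z,w_k/2)$. Let $\cJ$ consist of
the other obstacle variables located in $B(z,2Mw_k)$, together with all cloud variables. The mass in question is
at most $E[(E_\cJ(F-E_{\mathcal I}F))^2]$.

Since we are not in class 2), the box $B(z,Mw_k)$ lies strictly between the two sets that $E_j$ connects. The
variables in $\mathcal I$ only affect $B(z,w_k)$. If changing them changes $F$, there is a connection through this
box and none avoiding it, so that $\mathcal A_k(z)$ occurs. Thus $F-E_{\mathcal I}F$ vanishes outside
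$\mathcal A_k(z)$, an event that depends only on the variables in $\cJ$. By the Cauchy--Schwarz inequality,
\[
E\big[(E_\cJ(F-E_{\mathcal I}F))^2\big]\le\alpha_k\,E[(F-E_{\mathcal I}F)^2]
\le\alpha_k\sum_{i\in\mathcal I}\Inf_i(F).
\]
Summing over $z$ and $k$, we see that class 3) has mass at most $CI\sum_k\alpha_k$.

\smallskip
4) The remaining sets. For each location $x$ of such a set and each $k<K$, there is another location $x'$ with
$w_k/4<|x-x'|\le3Mw_k$. Start with one location, and for $k=K-1,\dots,0$ successively, add such a companion
to every location found so far. All these points are distinct, because
$2\sum_{i<k}3Mw_i<w_k/4$. The set therefore has at least $2^K\ge r^2$ elements, and class 4) has mass at most
$I/r^2$.

\smallskip
Adding the four contributions, we find that
\[
p(1-p)\le\Big(\frac{16}{\log M}+Cr\sum_k\alpha_k(t)+\frac Cr\Big)\,p'+b(t).
\]
By Lemma \ref{arms} and Markov's inequality, both $\sum_k\alpha_k(t)\le r^{-2}$ and $b(t)\le\beta/4$ hold
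on a set of values of $t$ of measure at least $\frac12$. On this set, \eqref{3.8} gives
$b\le\frac12p(1-p)$, and hence $p'\ge\frac1{40}\,p(1-p)\log M$. The non-decreasing function
$\log\frac p{1-p}$ thus increases on $[0,1]$ by at least $\frac1{80}\log M=\frac52\log\frac1\beta$. This
contradicts \eqref{3.8}, and proves the proposition.
\end{proof}

\section{The correlation length}

We now turn Proposition \ref{hole} into a finite size criterion, transfer this criterion to random
interlacements, and prove the main Theorem \ref{main}. The first step adapts the merging argument of
\cite{BT}, see also \cite{DGRS}.

\begin{prop}\label{merge}
There are integers $m$ and $n$, with $r\le m\le r^{-10}n$ and $n\le L_*$, such that for all
$u\in[\frac13u_*,u_2]$ and $x,y\in B_{2n}$,
\[
\bP_{u-1/r}[x\lr y\tin B_{10n}]\ge\theta_m(u)^2-r^{-10}.
\]
\end{prop}

\begin{proof}
Take $w$ and $\ell$ from Proposition \ref{hole}. Set $n=[\ell/40]w$, $m=[\sqrt\ell]w$ and
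$\Lambda=B_{10n}$. Outside an event of probability $C/\ell$, every box $B(z,w)$ with
$z\in w\Z^d\cap B_{5n}$ meets a cluster $\cC_z$ of $\cW^u\cap\Lambda$ that reaches $\partial B_{10n}$. We
condition on such a configuration. Let $J=\lceil d\log_2\ell\rceil$. We add, one after the other, $J+1$
clouds of scale $3w$ and density $\ell^{-1/3}/(J+1)$, with centers in $B_{6n}$.

Let $n_j=5n-jw[2n/(Jw)]$, so that $n_J\ge3n$. Let $N_j$ be the number of clusters of $\Lambda$, after $j$
clouds have been added, that contain some $\cC_z$ with $|z|\le n_j$. Then $N_0\le2^J$. We claim that with high
probability
\begin{equation}\label{4.1}
N_{j+1}\le\max\{1,N_j/2\}.
\end{equation}
Indeed, suppose that after $j$ clouds two distinct clusters $\cC$ and $\cC'$ contain some $\cC_z$ with
$|z|\le n_{j+1}$. Both meet $\partial B_k$ for every $k\in w\Z\cap(n_{j+1},n_j]$. Take a path of the lattice $w\Z^d$
within $\partial B_k$, from a point whose box $B(\cdot,w)$ meets $\cC$ to a point whose box meets $\cC'$. Let $z$ be
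its last point whose box meets $\cC$. Then $B(z,2w)$ meets both $\cC$ and another cluster counted in $N_j$,
and a center in $B(z,w)$ merges the two. As $k$ varies, we find at least $c\ell w^d/J$ such centers. The next cloud misses
them all with probability at most $\exp\{-c\ell^{2/3}/J^2\}$. When this happens for no $\cC$, \eqref{4.1}
holds.

So, outside an event of probability $1/\ell$, all $\cC_z$ with $|z|\le3n$ are connected after $J$ clouds. Assume
now that $\cW^u$ contains paths from $x$ to $\partial B(x,m)$ and from $y$ to $\partial B(y,m)$. By FKG, this
has probability at least $\theta_m(u)^2$. A center within distance $w$ of such a path joins it to one of these
$\cC_z$, and the last cloud provides no such center with probability at most $\exp\{-c\ell^{1/6}/J\}$. With
the clouds, $x$ and $y$ are therefore connected in $\Lambda$ with probability at least
$\theta_m(u)^2-C/\ell$. The clouds add up to one of admissible density, and Proposition \ref{remove} concludes the
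proof.
\end{proof}

We now drop the assumption \eqref{hyp}. Theorem \ref{sand} only transfers monotone events, so we express local
uniqueness through densities, as in \cite{DRS}. Given $m<n$ and $\vartheta>0$, we define for $y\in n\Z^d$ the
cube $Q_y=y+[0,n)^d$ and the events
\begin{align*}
G_y^+&=\{\text{some cluster of $B(y,10n)$ has at least $\tfrac34\vartheta n^d$ sites in each $Q_{y'}$, }|y'-y|\le n\},\\
G_y^-&=\{\text{fewer than $\tfrac32\vartheta n^d$ sites $x\in Q_y$ are connected to }\partial B(x,m)\}.
\end{align*}
The first is increasing and the second decreasing. We call $y$ \emph{good} when both occur. Every site $x$ of a
cluster as in $G_y^+$ is connected to $\partial B(x,m)$, provided that $2m\le n$. Counting sites in $Q_{y'}$, we
see that
\begin{equation}\label{glue}
\begin{array}{l}
\text{if $V\subseteq V'$, $y$ is good for $V$, $y'$ is good for $V'$, and $|y-y'|\le n$,}\\
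\text{then the clusters provided by $G_y^+$ and $G_{y'}^+$ intersect.}
\end{array}
\end{equation}

We use a cascade of scales in the manner of \cite{S12}. Let $q=2\cdot5^d$, $\ell_0=40(q+1)$ and
$L_k=n\ell_0^k$. For $Y\subseteq n\Z^d$, put $Y_0=Y$, and let $Y_{k+1}$ be the set of $x\in L_{k+1}\Z^d$
such that $B(x,4L_{k+1})$ contains two points of $Y_k$ at distance at least $30L_k$.

\begin{lem}\label{casc}
{\rm i)} Suppose that a $*$-path of $n\Z^d$ starts in $x+[0,L_k)^d$, with $x\in L_k\Z^d$, and leaves $B(x,3L_k)$. If it is
covered by at most $q$ sets, then $x\in Y_k$ for one of these sets $Y$.

{\rm ii)} There is a constant $\zeta>0$ with the following property. Let $n\ge r\ge C$,
$u\in[\frac12u_*,2u_*]$, and let $Y^u$ be the set of $y\in n\Z^d$ such that $\cV^u-y$ belongs to a given
increasing event depending only on $B_{10n}$. If $\IP[0\in Y^u]\le\zeta$, then
\[
\IP[x\in Y_k^{u+\delta/2}]\le2^{-2^k},\quad\text{for all $k\ge0$ and $x\in L_k\Z^d$.}
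\]
For a decreasing event, the same holds with $u-\delta/2$.
\end{lem}

\begin{proof}
i) This is clear for $k=0$. A path on scale $k+1$ has points at distances $L_{k+1}+40jL_k$ from $x$, for
$0\le j\le q$. Apply the induction hypothesis at these $q+1$ points. Two of them yield the same set $Y$.

ii) We use the decoupling inequality \cite[Theorem 1.1]{PT}. Consider two increasing events that depend on sets of
diameter at most $R$ at distance $s$. At level $u$, their intersection has probability at most the product of their
probabilities at level $(1-\eta)u$, plus $C(R+s)^d\exp\{-c\eta^2us^{d-2}\}$. For decreasing events one takes the
level $(1+\eta)u$.

The event $\{x\in Y_k\}$ is monotone and depends only on $B(x,10L_k)$. Let $p_k$ be its probability at level
$u\pm\frac\delta2(1-2^{-k})$, and $a=(9\ell_0)^{2d}$. Then
\[
p_{k+1}\le a\,p_k^2+CL_k^d\exp\{-c\,\delta^24^{-k}L_k\}.
\]
Since $\delta^2n\ge\sqrt n$, the last term is at most $2^{-2^{k+1}}/4a$ when $r$ is large. With
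$\zeta=1/4a$, induction gives $p_k\le2^{-2^k}/2a$.
\end{proof}

For small $\ve>0$, we now choose $r=\lceil\ve^{-100}\rceil$, so that $\delta\le\ve^{5/2}$.

\begin{prop}\label{crit}
For small $\ve$ and $u\in[\frac34u_*,\frac32u_*]$, at least one of the following holds:
\begin{itemize}
\item[{\rm a)}] $\IP[0\lr\partial B_n\tin\cV^u]\le n^{-d-1}$, for $n=L_*^4$,
\item[{\rm b)}] there are $v\in[u-\ve/4,u]$, $\vartheta>0$, and integers $r\le m\le n/2$, with $n\le L_*$, such that
\[
\IP[\cV^{v+\delta}\notin G_0^+]\le\zeta\quad\text{and}\quad\IP[\cV^{v-\delta}\notin G_0^-]\le\zeta.
\]
\end{itemize}
\end{prop}

\begin{proof}
If a) fails, then by Theorem \ref{sand} the assumption \eqref{hyp} holds with $u_0=u-\delta$. Take $m$ and $n$
from Proposition \ref{merge}. On $[u_2-\ve/8,u_2]$, the monotone function $\theta_m$ takes values in
$[r^{-3},1]$. So this interval contains an interval $[v-3\delta,v+3\delta]$ on which
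$\theta_m=(1+o(1))\vartheta$ as $\ve\to0$, where $\vartheta=\theta_m(v+3\delta)$.

Consider the finite range model at one of the levels $v\pm2\delta$, and the set
$\mathcal L=\{x;\ x\lr\partial B(x,m)\}$. Its range of dependence is at most $3m$, and $(m/n)^d=o(\vartheta^2)$.
By Chebyshev's inequality, $|\mathcal L\cap Q_y|/(\vartheta n^d)$ tends to $1$ in probability. In particular
$\bP_{v-2\delta}[G_0^-]\to1$.

At level $v+2\delta$, let $x,y\in B_{2n}$ with $|x-y|>3m$. If they are connected, both belong to
$\mathcal L$. By Proposition \ref{merge}, applied at level $v+3\delta$,
\[
\bP_{v+2\delta}[x,y\in\mathcal L,\ x\nlr y\tin B_{10n}]\le\theta_m(v+2\delta)^2-\vartheta^2+r^{-10}=o(\vartheta^2).
\]
Hence, with probability tending to $1$, only $o(\vartheta^2n^{2d})$ pairs in $\mathcal L\cap B_{2n}$ are not
connected in $B_{10n}$. Some site of $\mathcal L\cap Q_0$ is then connected to all but $o(\vartheta n^d)$ sites of
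$\mathcal L\cap B_{2n}$. This shows that $\bP_{v+2\delta}[G_0^+]\to1$, and b) follows from Theorem \ref{sand}.
\end{proof}

\begin{thm}[Quasi-polynomial correlation length]\label{main}
For every $d\ge3$ there are constants $c_0,c>0$ such that \eqref{0.2} and \eqref{0.3} hold for all
$0<\ve\le c$ and $R\ge\xi(\ve)=\exp\{c_0\log^2(1/\ve)\}$.
\end{thm}

\begin{proof}
Choose $c_0$ so that $\xi(\ve)\ge L_*^8$. We examine the two cases of Proposition \ref{crit}.

In case a), let $Y=\{y;\ Q_y\lr\partial B(y,3n)\}$, so that $\IP[0\in Y^u]\le1/n$. The cubes visited by an
open path from $B_R$ to $\partial B_{2R}$ define a $*$-path in $Y$. We apply Lemma \ref{casc} with the largest
$k$ such that $10L_k\le R$. For $R\ge n^2$, this gives
\begin{equation}\label{4.3}
\IP[B_R\lr\partial B_{2R}\tin\cV^{u+\delta/2}]\le C\,2^{-2^k}\le e^{-R^c}.
\end{equation}
In particular $u+\delta/2\ge u_*$.

In case b), we work at level $v$ in the planar lattice $n\Z^2\times\{0\}$. By \eqref{glue}, an infinite path
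of good points starting in $B_{R/2}$ yields an infinite open path from $B_R$ in $\Z^2\times[-10n,10n]^{d-2}$.
If there is no such path of good points, planar duality provides a $*$-circuit around $B_{R/4}$ of points that
are not good. This circuit meets the positive first axis at some $t\ge R/4$, and has diameter at least $t$. Apply Lemma
\ref{casc} to the two sets where $G^+$, respectively $G^-$, fails. For $R\ge\xi(\ve)$, the probability of
such a circuit is at most
\begin{equation}\label{4.4}
\sum_{t\ge R/4}C\exp\{-c(t/n)^c\}\le e^{-R^c}.
\end{equation}
In particular $u-\ve/4\le v\le u_*$.

It follows that a) holds at $u=u_*+\ve/2$, and that
\begin{equation}\label{4.5}
\text{b) of Proposition \ref{crit} holds at }u=u_*-\ve/2.
\end{equation}
The bounds \eqref{0.2} and \eqref{0.3} now follow from \eqref{4.3}, \eqref{4.4} and monotonicity.
\end{proof}

\begin{remark}
1) The equality $u_*=u_{**}$ of \cite{D1} is an immediate consequence of \eqref{0.2}. No result of
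\cite{D1,D2,D3} has been used.

2) The only step that costs more than a power of $1/\ve$ is the bound on class 4) in Section 3. There, a
scale ratio $r^C$ is spent to double the size of a spectral set. A polynomial bound on the correlation length
would follow if this doubling could be obtained with a bounded ratio.
\end{remark}

\section{Near-critical disconnection}

In this section we combine the estimates of Section 4 with the solidification estimates of \cite{NS}, and
prove \eqref{0.5}. The Brownian capacity $\Cp$ is normalized by the Dirichlet form
$\frac12\int|\nabla f|^2$.

\begin{thm}\label{disc}
There is a constant $c_5>0$ with the following property. Let $A\subset(-b,b)^d$ be compact, with
$\Cp(A)=\Cp(\mathring A)$. If $\ve_N\to0$ and $\ve_N\ge\exp\{-c_5\sqrt{\log N}\}$, then \eqref{0.5} holds.
\end{thm}

We write $\ve=\ve_N$ and $u=u_*-\ve$. We fix $\kappa\in(0,1)$, which will be sent to $0$ at the end, and take $N$
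large. The constant $c_5$ is chosen so that $\xi(\kappa\ve)\le N^{1/(2d)}$ for large $N$. We will use the
following consequence of Kac's formula. If $\mu$ is a finitely supported measure with mass $|\mu|$, and
$\sigma=\max_x\sum_yg(x,y)\mu(y)$, then
\begin{equation}\label{kac}
\int\Big(\sum_{j\in\Z}\mu(\gamma_j)\Big)^p\nu(d\gamma)\le p!\,\sigma^{p-1}|\mu|,\quad\text{for }p\ge1.
\end{equation}

\begin{proof}[Proof of the lower bound]
We change the measure as in \cite{LS}. Since $\ve\to0$, a linear tilt is enough. Let $A'$ be a compact
neighborhood of $A$ with $\Cp(A')\le\Cp(A)+\kappa$, and let $e$ be the equilibrium measure of
$(NA')\cap\Z^d$. The Dirichlet principle, with a smooth test function, gives
$\limsup N^{2-d}|e|\le\frac1d\Cp(A')$. Put $\lambda=(1+2\kappa)\ve/2u$ and
$\Phi(\gamma)=\lambda\sum_je(\gamma_j)$, and let $\widetilde\IP$ govern the Poisson process with intensity
$u(1+\Phi)\nu$. By \eqref{kac}, its relative entropy with respect to the interlacement at level $u$ is
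\[
\mathcal H=u\int\big((1+\Phi)\log(1+\Phi)-\Phi\big)\,d\nu\le\frac u2\int\Phi^2\,d\nu\le u\lambda^2|e|.
\]

Let $R=[\sqrt N]$, $z\in(NA)\cap\Z^d$ and $D=B(z,2R)$. Under $\nu$, given the portion of a trajectory between
its first and last visits to $D$, the two remaining parts are walks conditioned not to return to $D$. The
support of $e$ is at a distance of order $N$ from $D$. Hence, for $y\in D$, reversibility and the sweeping
identity give
\[
E_y\Big[\sum_je(X_j);\widetilde H_D=\infty\Big]
=\sum_xe(x)P_x[X_{H_D}=y]P_x[H_D=\infty]\ge(1-o(1))\,e_D(y).
\]
The conditional mean of $\Phi$ given this portion is thus at least $2\lambda(1-o(1))$. It follows that under
$\widetilde\IP$ the vacant set in $D$ is stochastically dominated by $\cV^{u_*+\kappa\ve}$. By \eqref{0.2} and a
union bound over $z$, we find that $\widetilde\IP[\cD_N^u]\to1$. The entropy inequality
$\widetilde\IP[\cD_N^u]\log(1/\IP[\cD_N^u])\le\mathcal H+\log2$ now gives the lower bound, after letting
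$\kappa\to0$.
\end{proof}

For the upper bound we follow the scheme of \cite{S17} and \cite[Section 4]{NS}, keeping track of $\ve$. We
take $v,m,n,\vartheta$ and $\delta$ from \eqref{4.5}, with $\kappa\ve$ in place of $\ve$. Then
$v-\delta\ge u_*-\kappa\ve$, and $K=\lceil\delta^{-2}\rceil$ is $N^{o(1)}$. For a constant
$\eta\in(0,\frac1{10})$ to be fixed below, we choose $k$, and a multiple $\widehat L$ of $L=100L_k$, such that,
up to constant factors,
\[
L=N^{\frac{1+2\eta}{d-1}}\quad\text{and}\quad\widehat L=N^{1-\eta}.
\]
Note that $2^k\ge N^c$, with $c$ independent of $\eta$.

For $z\in L\Z^d$, put $D_z=B(z,10L)$ and $\chi=\cp(D_z)$. Order the excursions of the interlacement from $D_z$
to the complement of $B(z,KL)$ by label, and then by time. Let $\cV_z$ be the set of sites not visited, in this
order, up to the end of excursion number $[v\chi]$. Any two of the sets $\cV_z$ are nested. We say that $z$ is
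\emph{regular} when
\begin{itemize}
\item[--] for each of the two sets $Y=\{y;\ \cV_z\notin G_y^\pm\}$, the set $Y_k$ misses $B(z,3L)$, and
\item[--] the sum of $e_{D_z}$ along the first $[v\chi]$ excursions is at least $(v-\delta)\chi$.
\end{itemize}
Both conditions depend only on these first excursions.

\begin{lem}\label{reg}
There is a constant $c_6>0$, independent of $\eta$, such that for any finite $\cC\subset L\Z^d$ with mutual
distances at least $3KL$,
\[
\IP[\text{\rm no $z\in\cC$ is regular}]\le\exp\{-N^{c_6}|\cC|\}.
\]
\end{lem}

\begin{proof}
List the excursions attached to all $z\in\cC$ in their common order. Condition on the past and on the index $z$ of
the next one. By Lemma \ref{entr}, this excursion then has a density $(1+O(1/K))/\chi$ with respect to the
measure $\sum_xe_{D_z}(x)P_x$ on excursions. We sample the index first, and then the excursion by soft local times,
using an independent Poisson process for each $z$. Let $\cE_z(h)$ be the collection of points of height at most $h$
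in the process attached to $z$.

Outside an event of probability $\exp\{-c\delta^2\chi\}\le e^{-N^c}$, one has
$\big||\cE_z(h)|-h\chi\big|\le\delta\chi/100$ for all $h\le2v$. The maximum and the minimum of the soft local
time at $z$ are always in a ratio at most $1+C\delta^2$. On this event, it follows that for $|h-v|\le\delta$,
\begin{equation}\label{5.2}
\cE_z(h-\delta/10)\subseteq\{\text{the first $[h\chi]$ excursions at $z$}\}\subseteq\cE_z(h+\delta/10).
\end{equation}
By monotonicity, $z$ is then regular as soon as three further conditions hold: the vacant set of
$\cE_z(v+\delta/10)$ satisfies the requirement concerning $G^+$, the vacant set of $\cE_z(v-\delta/10)$ satisfies that
concerning $G^-$, and the sum of $e_{D_z}$ along $\cE_z(v-\delta/10)$ is at least $(v-\delta)\chi$. All these events
are independent for distinct $z$, and it remains to see that each condition fails with probability at most
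$e^{-N^c}$.

The number of trajectories up to level $h$ that visit $D_z$ is Poisson with mean $h\chi$, and after each excursion a
trajectory returns with probability at most $C/K$. Outside an event of probability $e^{-N^c}$, the numbers of
excursions at the levels $v\pm\delta/2$ are therefore within $\delta\chi/10$ of $(v\pm\delta/2)\chi$. By
\eqref{5.2}, the excursions at level $v+\delta/2$ then contain $\cE_z(v+\delta/10)$, and those at level $v-\delta/2$
are contained in $\cE_z(v-\delta/10)$. The first two conditions are now controlled by Lemma \ref{casc} ii). The
third one concerns a sum of a Poisson number, with mean $(v-\delta/10)\chi$, of i.i.d.~non-negative variables with mean at
least $1-C/K$ and second moment at most $2$. It fails with probability at most $\exp\{-c\delta^2\chi\}$.
\end{proof}

Call $z$ \emph{free} if it is regular and has fewer than $[v\chi]$ excursions at level $u$. In this case
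$\cV_z\subseteq\cV^u$.

\begin{lem}\label{free}
If $z_0,\dots,z_j$ is a path of free points in $L\Z^d$, then $B(z_0,L)\lr B(z_j,L)$ in $\cV^u$.
\end{lem}

\begin{proof}
Call $y\in n\Z^d$ a defect if it is not good for some $\cV_{z_i}$ with $|y-z_i|\le2L$. In a ball of radius
$10L_k$, the defects are covered by at most $q$ of the sets $Y$ from the definition of regularity. By Lemma
\ref{casc} i), the $*$-components of defects have diameter less than $L/10$.

Follow the straight segments joining the points $z_i$ in the lattice $n\Z^d$. Go around each outermost component
that meets or encloses a part of them, along its exterior $*$-boundary. This boundary contains no defect, and it is
connected, see \cite[Lemma 2.1]{DP} and \cite{T}. We obtain a path without defects from $B(z_0,L/2)$ to
$B(z_j,L/2)$, which stays within distance $L$ of the $z_i$. Since the sets $\cV_{z_i}$ are nested and contained in
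$\cV^u$, the claim follows from \eqref{glue}.
\end{proof}

We need two results from \cite{NS}. The first is the capacity lower bound \cite[Corollary 3.4]{NS}. Fix a compact
set $A'$ of positive capacity, $a>0$ and $p\in(0,1)$. Let $U_0$ be a bounded Borel set that contains the
$a$-neighborhood of $A'$. Let $\Sigma$ be a compact set that Brownian motion from any point of $\partial U_0$ enters
with probability at least $p$ before moving a distance $\rho$. Then, uniformly in $U_0$ and $\Sigma$,
\begin{equation}\label{solid}
\Cp(\Sigma)\ge(1-o(1))\Cp(A'),\quad\text{as }\rho\to0.
\end{equation}
The second is \cite[Proposition A.1]{NS}. As $K,L\to\infty$, uniformly over finite sets $\cC\subset L\Z^d$ with mutual
distances at least $KL$,
\begin{equation}\label{capcomp}
d\,\cp\Big(\bigcup_{z\in\cC}(z+[0,L)^d)\cap\Z^d\Big)\ge(1-o(1))\Cp\Big(\bigcup_{z\in\cC}z+[0,L]^d\Big).
\end{equation}

\begin{proof}[Proof of the upper bound]
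We may assume that $\mathring A\neq\emptyset$. Fix a compact $A'\subset\mathring A$ of positive capacity. Put
$J=(\widehat L/L)^{d-1}$, which is of order $N^{d-2-(d+1)\eta}$, and fix $\eta$ so that $(d+1)\eta<c_6$. We split
$L\Z^d$ into $(3K)^d$ sublattices and apply Lemma \ref{reg} with a union bound. Outside an event of probability
$\exp\{-N^{d-2}\}$, which is negligible, at most $J/K$ points of $L\Z^d\cap B_{(b+1)N}$ are not regular. We
assume that this is so, and that $\cD_N^u$ occurs.

Let $\mathcal U$ be the set of $z\in L\Z^d$ that can be joined to the complement of $B_{(b+1)N}$ by a path of
$L\Z^d$ whose points in $B_{(b+1)N}$ are all free. By Lemma \ref{free}, $z\notin\mathcal U$ when
$B(z,L)\subseteq NA$. Moreover, a point outside $\mathcal U$ with a neighbor in $\mathcal U$ lies in $B_{(b+1)N}$ and
is not free.

Tile space with cubes of side $\widehat L$, and call a cube \emph{inner} if at most half of its points in $L\Z^d$
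belong to $\mathcal U$. Let $U_0$ be the union of the closed inner cubes, scaled by $1/N$. It is bounded, and it
contains a neighborhood of $A'$ that does not depend on $N$. For each inner cube that touches a cube that is not
inner, consider the concentric cube of side $3\widehat L$. Keep a maximal family of these larger cubes with mutual
distances at least $\widehat L$.

In each larger cube, both $\mathcal U$ and its complement have density at least $c$. By the isoperimetric
inequality of \cite[(A.3)--(A.6)]{DP}, there are then $cJ$ parallel lattice lines that meet both sets within the cube.
Each such line carries a point that is not free. After discarding the points that are not regular, we can select
in the cube $[cJ/K^{d-1}]$ regular points that are not free, and whose projections along these lines are at mutual
distances at least $3KL$. Let $\cC$ be the set of all selected points, and
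$\Sigma=\frac1N\bigcup_{z\in\cC}(z+[0,L]^d)$.

The uniform probability on the cubes $z+[0,L]^d$ selected in one larger cube has Newtonian energy at most
\[
\frac{CK^{d-1}}J\Big(L^{2-d}+(KL)^{2-d}\,\frac{\widehat L}{KL}\Big)\le C\widehat L^{2-d}.
\]
Their union thus has capacity at least $c\widehat L^{d-2}$. Every point of $\partial U_0$ is within distance
$10\widehat L/N$ of all points of some larger cube of the family, scaled by $1/N$. Hence Brownian motion from such a
point enters $\Sigma$, before moving a distance $20\widehat L/N$, with probability at least $c$. By \eqref{solid} and
\eqref{capcomp}, the set $F=\bigcup_{z\in\cC}D_z$ satisfies
\begin{equation}\label{5.5}
\cp(F)\ge(1-o(1))\,\frac1d\,N^{d-2}\Cp(A').
\end{equation}

The number of possible sets $\cC$ is at most
$\exp\{C(N/\widehat L)^dJ\log N\}\le\exp\{CN^{d-2-\eta}\log N\}$, and this is $\exp\{o(\ve^2N^{d-2})\}$. It
therefore suffices to bound, for a fixed $\cC$ satisfying \eqref{5.5}, the probability that all its points are regular
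and not free. Let
\[
\mu=\sum_{z\in\cC}e_F(D_z)\,e_{D_z}/\chi .
\]
Its mass is $\cp(F)$, and $\mu\le(1+C/K)e_F$ by Lemma \ref{entr}. So $\sigma\le1+C/K$ in \eqref{kac}. Let $\Xi$ be
the sum of $\mu$ along all trajectories at level $u$. On the event in question,
$\Xi\ge(v-\delta)\cp(F)\ge(u_*-\kappa\ve)\cp(F)$. By \eqref{kac},
$\log\mathbb E[e^{\lambda\Xi}]\le u\lambda\cp(F)/(1-\lambda\sigma)$ for $0<\lambda<1/\sigma$. Optimizing in
$\lambda$, we bound the probability by
\[
\exp\Big\{-\big(\sqrt{u_*-\kappa\ve}-\sqrt u\big)^2\,\frac{\cp(F)}\sigma\Big\}
\le\exp\Big\{-\frac{(1-\kappa)^2\ve^2}{4u_*}\,\frac{\cp(F)}\sigma\Big\}.
\]
We insert \eqref{5.5}, let $N\to\infty$, and then let $\kappa\to0$ and $A'$ increase to $\mathring A$. This completes
the proof of Theorem \ref{disc}.
\end{proof}

\begin{remark}
By monotonicity in $u$, Theorem \ref{disc} also gives information at the critical level: for large $N$,
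\[
\IP[\cD_N^{u_*}]\ge\exp\{-N^{d-2}e^{-c\sqrt{\log N}}\}.
\]
One may ask whether \eqref{0.5} persists when $\ve_N$ is a negative power of $N$. Our proof would give this for a small
power if the correlation length were known to be polynomial.
\end{remark}

\appendix
\section{Appendix}

We prove here a quantitative form of the comparison of entrance distributions that is used in \cite{S17}.

\begin{lem}\label{entr}
Let $D=B_L$, $K\ge C$, and let $F$ be a finite set with $F\cap B_{KL}=D$. For each $x\notin B_{KL}$ there is a
number $a\ge0$ such that
\[
P_x[X_{H_F}=y]=a\,e_D(y)\,(1+O(1/K)),\quad\text{for all }y\in D.
\]
The same holds with $e_F(y)$ on the left side.
\end{lem}

\begin{proof}
Let $F'=F\setminus D$, and write $g_F$ and $g_{F'}$ for the Green functions of the walk killed on these sets. The
function $\psi=g_{F'}(\cdot,x)$ is non-negative and harmonic in $B_{KL}$. By the Harnack inequality and the gradient
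estimate, $\psi=\psi(0)(1+O(1/K))$ on $B_{2L}$. From outside $B_{KL}$, the walk enters $D$ with probability $O(1/K)$.
Hence, for $y'\in\partial B_{2L}$,
\[
g_F(y',x)=\psi(y')-E_{y'}[\psi(X_{H_D});H_D<H_{F'}]=\psi(0)\big(P_{y'}[H_D=\infty]+O(1/K)\big),
\]
and $P_{y'}[H_D=\infty]\ge c$. Let $\tau$ be the entrance time of $\partial B_{2L}$. By reversibility,
\[
P_x[X_{H_F}=y]=E_y[g_F(X_\tau,x);\tau<\widetilde H_D]=\psi(0)\,e_D(y)\,(1+O(1/K)).
\]
The last claim follows since $P_x[X_{H_F}=y]/g(x,0)\to e_F(y)$ as $x\to\infty$.
\end{proof}

\end{document}
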